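# The expansion maps of self-affine tilings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which linear maps of $\mathbb R^d$ are expansions of self-affine tilings. The Perron condition is sufficient in every dimension, with no diagonalizability assumption and without passing to a power of the map. This proves a conjecture of Kenyon and Solomyak. It also completes the proof of Thurston's assertion that every complex Perron number is the expansion of a self-similar tiling of the plane. We solve the same problem for tilings with a prescribed finite group of symmetries normalized by the expansion.

## 1. Introduction

We use the standard definitions of [KS]. A *tile* is a nonempty compact subset of $X=\mathbb R^d$ that is the closure of its interior. A *tiling* is a covering of $X$ by tiles with disjoint interiors, together with an equivalence relation $\sim$ ("same type") with finitely many classes, such that equivalent tiles are translates. For a tile $T$, the notation $T+v\sim T$ means that $T+v$ is a tile of the same type. A *period* is a vector $v$ with $T+v\sim T$ for all $T$.

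A *patch* is a finite set of tiles. Patches are compared by translations that preserve types. A tiling has *finite local complexity* (FLC) if, up to translation, it has finitely many patches of diameter at most $r$, for each $r$. It is *repetitive* if the copies of each patch are relatively dense.

Let $\phi\in GL(X)$ be *expanding*, meaning that all its eigenvalues have modulus greater than $1$. A repetitive FLC tiling is *self-affine with expansion $\phi$* if

* $\phi T$ is a union of tiles for each tile $T$, and
* $S+\phi v\sim S$ whenever $T+v\sim T$ and $S\subset\phi T$ is a tile.

The basic question, raised by Thurston [Th], is which maps $\phi$ occur.

### Previous results

A *complex Perron number* is an algebraic integer $\lambda$, possibly real, whose Galois conjugates other than $\lambda$ and $\bar\lambda$ have modulus less than $|\lambda|$.

*Necessity.* Thurston showed that if $z\mapsto\lambda z$ is an expansion in $\mathbb C$, then $\lambda$ is complex Perron. Kenyon and Solomyak [KS] proved that the condition defined below is necessary for diagonalizable $\phi$. Kwapisz [Kw] extended the necessary condition to nondiagonalizable maps.

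*Sufficiency.* Dimension one follows from Lind's theorem [Li]. Thurston asserted that every complex Perron number $\lambda$ with $|\lambda|>1$ occurs in the plane, and Kenyon [Ke] published a construction. As reported in [KS, §1], that proof is incomplete: a version of it gives the expansion $\lambda^k$ for large $k$, but not $\lambda$ itself. Kenyon and Solomyak conjectured sufficiency in all dimensions. The survey [S3, §5.4] lists this as a conjecture even in the weak form that allows a power of $\phi$.

### Results

Let $m(\lambda,k)$ be the number of Jordan blocks of size $k$ and eigenvalue $\lambda$ in the complex Jordan form of $\phi$. Call $\phi$ *Perron* if its eigenvalues are algebraic integers and
$$m(\mu,k)\ge m(\lambda,k)\quad\text{for all }k$$
whenever $\lambda$ is an eigenvalue and $\mu$ is a Galois conjugate of $\lambda$ with $|\mu|\ge|\lambda|$. For diagonalizable maps this is the condition of [KS, Theorem 3.1].

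**Theorem A.** *An expanding linear map of $\mathbb R^d$ is the expansion of a self-affine tiling if and only if it is Perron.*

We prove this with symmetry. Let $G\subset GL(X)$ be a finite group with $\phi G\phi^{-1}=G$, and let $\Delta$ be the group generated by $\phi$ and $G$. A tiling is *$G$-symmetric* if $G$ permutes its tiles and preserves the relation $\sim$.

All representations of $\Delta$ will be finite-dimensional, and we write $\phi$ for the action of $\phi$ in each. Fix $\nu\ge1$ such that $\phi^\nu$ is central in $\Delta$. For a real representation $U$, let $U^{\ge t}$ be the spectral subspace of $\phi$ for the eigenvalues of modulus at least $t$. Define $U^{<t}$, $U^{\le t}$ and $U^{=t}$ similarly. These are also spectral subspaces of $\phi^\nu$, so they are $\Delta$-invariant.

A representation $W$ over $\mathbb Q$ is *integral* if the eigenvalues of $\phi$ on it are algebraic integers. A real representation is *dominant* if it is isomorphic to $(W\otimes\mathbb R)^{\ge t}$ for some integral $W$ and some $t>1$.

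**Theorem B.** *The following are equivalent.*

1. *There is a $G$-symmetric self-affine tiling of $X$ with expansion $\phi$.*
2. *$X$ is a direct sum of dominant representations of $\Delta$.*
3. *There is a tiling as in (1) with no nonzero period and with the origin in the interior of a tile.*

**Corollary C.** *Let $|\lambda|>1$. Put $\mathbb F=\mathbb R$ if $\lambda$ is real and $\mathbb F=\mathbb C$ otherwise, and let $G\subset GL_k(\mathbb F)$ be finite. Then $\mathbb F^k$ has a $G$-symmetric self-affine tiling with expansion $x\mapsto\lambda x$ if and only if $\lambda$ is complex Perron and $G$ is conjugate in $GL_k(\mathbb F)$ to a subgroup of $GL_k(\mathbb Q(\lambda))$.*

In the plane this gives the two general existence theorems stated in [Ke]. In $\mathbb R^3$ it says, for example, that a dilation by $\lambda>1$ is compatible with icosahedral symmetry exactly when $\lambda$ is a Perron number and $\sqrt5\in\mathbb Q(\lambda)$.

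The proof also removes the passage to a power from the main theorem of [S2]. The terms in the next statement are recalled in §6.

**Theorem D.** *Every pseudo-self-affine tiling with expansion $\phi$ is mutually locally derivable with a self-affine tiling with the same expansion $\phi$.*

As in [KS] and [S2], tiles are not required to be connected, and we make no claim that ours are.

### Method

Following Thurston, we regard the tiled space as a subspace $E$ of a larger space $E\oplus K$ containing an invariant lattice. Earlier constructions subdivide tiles directly. We instead iterate an operator on Lipschitz graphs over $E$, made of three local steps:

1. Pin the graph to the lattice points that it nearly meets.
2. Round it using a much finer lattice, and smooth the result.
3. Apply $\phi$.

Rounding gives finite local complexity. The map $\phi$ flattens graphs, which pays for the slope introduced by the first two steps. Pinning gives a fixed point of the operator itself, so no power is needed. A region without pins becomes so flat that it must acquire one, and this makes the fixed point repetitive. Tiles are extracted only at the end.

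The flattening, and the idea of planting a special configuration to obtain repetitivity, come from [Ke]. The principal new result is sufficiency (§§3–4). In §5 we give a short proof of necessity that also covers symmetry.

## 2. Linear algebra

**Lemma 2.1.** *If $G$ is trivial, then $\phi$ is Perron if and only if $X$ is a direct sum of dominant representations.*

*Proof.* A rational matrix has the same Jordan block counts at conjugate eigenvalues. So $\phi$ is Perron on a dominant representation, and direct sums of Perron maps are Perron.

Conversely, let $\phi$ be Perron. Choose $k$ and a monic irreducible $p\in\mathbb Z[x]$ such that $m(\lambda,k)>0$ for some root $\lambda$ of $p$. Let $t$ be the least modulus of such a root. Then $m(\mu,k)>0$ for every root $\mu$ with $|\mu|\ge t$. Remove one block of size $k$ for each of these roots. The removed blocks form $(W\otimes\mathbb R)^{\ge t}$, where $W=\mathbb Q[x]/(p^k)$ and $\phi$ acts by $x$. The remaining blocks form a real Perron map. Induct on the dimension. ∎

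**Norms.** Let $U$ be a real representation with a $G$-invariant Euclidean norm $|\cdot|_0$. If all eigenvalues of $\phi$ have modulus greater than $a$, then
$$|x|^2=\sum_{j\ge0}a^{2j}|\phi^{-j}x|_0^2$$
defines a $G$-invariant Euclidean norm with $|\phi x|\ge a|x|$. If all have modulus less than $b$, then $\sum_{j\ge0} b^{-2j}|\phi^jx|_0^2$ similarly gives one with $|\phi x|\le b|x|$. We write $B(x,r)$ for closed balls, $B^\circ(x,r)$ for open balls, and $B_r=B(0,r)$.

**Rational subspaces.** A subspace of $W\otimes\mathbb R$ is *rational* if it is spanned by vectors of $W$. The *rational hull* of a subspace is the smallest rational subspace containing it. The rational hull of a $\Delta$-invariant subspace is $\Delta$-invariant.

Call $W$ *primary* if the characteristic polynomial of $\phi^\nu$ is a power of an irreducible polynomial $p$. Since $\phi^\nu$ is central, every $W$ is a direct sum of primary representations. In a primary representation, every root of $p$ is an eigenvalue of $\phi^\nu$ on each nonzero $\phi$-invariant rational subspace or quotient.

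## 3. From patterns to tilings

Let $E$ be a real representation of $\Delta$ with a $G$-invariant Euclidean norm such that $|\phi x|\ge a|x|$, where $a>1$. Given an equivalence relation $\approx$ on $E$, write $x\approx_r y$ if $x+u\approx y+u$ for all $u\in B_r$.

Call $\approx$ a *pattern* if it satisfies the following axioms.

* **(A1)** Distances between distinct equivalent points have a positive lower bound.
* **(A2)** For every $r$ there is $r'$ such that every $\approx_r$-class meets every ball of radius $r'$.
* **(A3)** If $x\approx y$, then $\phi x\approx\phi y$, and $gx\approx gy$ for all $g\in G$.

One should read $x\approx y$ as "the structure looks the same near $x$ and near $y$". Since $\phi^{-1}B_r\subset B_r$, each $\approx_r$ also satisfies (A3). A *period* of the pattern is a vector $v$ with $x\approx x+v$ for all $x$.

The axioms do not depend on the norm. The product of patterns on $E_1$ and $E_2$ is a pattern on $E_1\oplus E_2$, and it has no nonzero period if neither factor has one.

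**Proposition 3.1.** *Given a pattern on $E$, there are a number $r_*$ and a $G$-symmetric self-affine tiling with expansion $\phi$, with $0$ interior to a tile, such that for every tile $T$ and every $y\in T$,*
$$y\approx_{r_*}y+v\ \Longrightarrow\ T+v\sim T\ \Longrightarrow\ y\approx y+v. \tag{3.1}$$

*Proof.* We redraw a Voronoi decomposition using a power of $\phi$, in the spirit of [PS, S2]. We then remove the power by a common refinement, as one does for Markov partitions.

*Step 1: iterated rounding.* Let $\Lambda$ be the $\approx$-class of $0$. It is $G$-invariant. Choose $\rho,\sigma>0$ so that every point of $E$ is within $\rho$ of $\Lambda$ and distinct points of $\Lambda$ are more than $4\sigma$ apart. Let $N(y)$ be the barycenter of the points of $\Lambda$ nearest to $y$. Then:

* $|N(y)-y|\le\rho$, and $N$ takes finitely many values on bounded sets;
* $N$ commutes with $G$;
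* $N=x$ on $B(x,2\sigma)$ for $x\in\Lambda$;
* $N(y+v)=N(y)+v$ if $y\approx_\rho y+v$.

Put $r_0=\rho+\sigma$, and choose $A=\phi^n$ with $\|A^{-1}\|r_0\le\sigma$. Define
$$c_0=N,\qquad c_{k+1}(y)=N\big(A^{-1}c_k(Ay)\big).$$
By induction,
$$|c_k(y)-y|\le r_0,\qquad |A^{-1}c_k(Ay)-y|\le\sigma. \tag{3.2}$$
Thus $c_k(y)$ is a value of $N$ at a point within $\sigma$ of $y$. In particular, $c_k=x$ on $B(x,\sigma)$ for every $x\in\Lambda$ and every $k$. Since $A$ normalizes $G$, each $c_k$ commutes with $G$. Induction using (A3) and (3.2) also gives
$$y\approx_{r_0}y+v\ \Longrightarrow\ c_k(y+v)=c_k(y)+v. \tag{3.3}$$

Let $\Omega_0$ be the set of points $y$ having a neighborhood on which all $c_k$ with $k$ large equal one constant, denoted $c(y)$. This set is open and $G$-invariant, and it contains $\Lambda$. If $Ay\in\Omega_0$, then $y\in\Omega_0$ and $c(y)=N(A^{-1}c(Ay))$. Hence $\Omega_0$ contains $\bigcup_jA^{-j}\Lambda$, and so it is dense.

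*Step 2: the tiles.* On the open dense set $\Omega=\bigcap_{0\le i<n}\phi^{-i}\Omega_0$, define
$$\ell(y)=\big(c(y),c(\phi y),\dots,c(\phi^{n-1}y)\big).$$
This function is locally constant and takes finitely many values on bounded sets. For each value $w=(w_0,\dots,w_{n-1})$, put
$$U_w=\ell^{-1}(w),\qquad T_w=\overline{U_w}\subset B(w_0,r_0).$$
The $U_w$ form a locally finite family of disjoint open sets with dense union. So the $T_w$ are tiles, have disjoint interiors, and cover $E$. The origin lies in $\Omega$, so it is interior to a tile.

We have $c(\phi^igy)=(\phi^ig\phi^{-i})\,c(\phi^iy)$ for $g\in G$. Hence $G$ permutes the sets $U_w$, and therefore the tiles.

The open dense set $\phi^{-1}\Omega$ is contained in $\Omega$. On it, $\ell(y)=\psi(\ell(\phi y))$, where
$$\psi(w_0,\dots,w_{n-1})=\big(N(A^{-1}w_{n-1}),w_0,\dots,w_{n-2}\big).$$
Thus $\phi U_w\cap\Omega=\bigcup_{\psi(w')=w}U_{w'}$. Taking closures gives
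$$\phi T_w=\bigcup_{\psi(w')=w}T_{w'}.$$

*Step 3: the types.* We claim that if $y\in T_w$ and $y\approx_{4r_0}y+v$, then $T_w+v$ is a tile. By (3.3) and (A3), for $y'\in B^\circ(y,3r_0)$ we have $y'\in\Omega$ if and only if $y'+v\in\Omega$, and then
$$\ell(y'+v)=\ell(y')+(v,\phi v,\dots,\phi^{n-1}v).$$
Let $w'=w+(v,\dots,\phi^{n-1}v)$. Since $U_w\subset B(y,2r_0)$ and $U_{w'}\subset B(y+v,2r_0)$, it follows that $U_{w'}=U_w+v$. This proves the claim.

Declare $T+v\sim T$ when $y\approx_{4r_0}y+v$ for all $y\in T$. This is an equivalence relation on tiles. By (A3), it is preserved by $G$. Also by (A3), if $T+v\sim T$ and $S\subset\phi T$ is a tile, then $S+\phi v\sim S$. Tiles have diameter at most $2r_0$, so (3.1) holds with $r_*=6r_0$.

Finally, if a patch lies in $B(x,r)$ and $x\approx_{r+4r_0}x+v$, then its translate by $v$ is a patch with the same types. By (A2), the patch has a copy in every ball of some radius depending only on $r$. This is repetitivity. Taking a ball about $0$ and using local finiteness gives FLC and the finiteness of the set of types. ∎

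## 4. Construction of patterns

**Proposition 4.1.** *Every nonzero dominant representation carries a pattern with no nonzero period.*

By taking products we may assume that the representation is $E=V^{\ge t}\neq0$, where $V=W\otimes\mathbb R$, $t>1$, and $W$ is integral and primary. Put $K=V^{<t}$, and write $z=(z_E,z_K)$ for $z\in V=E\oplus K$.

Take a basis $(e_i)$ of $W$, and let $\Gamma$ be the group generated by the vectors $\phi^jge_i$, with $j\ge0$ and $g\in G$. The characteristic polynomial of $\phi$ is monic with integer coefficients, so $\Gamma$ is finitely generated. It is therefore a lattice in $V$, and
$$\phi\Gamma\subset\Gamma,\qquad G\Gamma=\Gamma.$$

Since $W$ is primary, we have two facts.

* **(F1)** $\Gamma+E$ is dense in $V$. Otherwise Kronecker's theorem puts $E$ in a proper rational subspace. The quotient of $V$ by the rational hull of $E$ is then nonzero, but has no eigenvalue of modulus at least $t$.
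* **(F2)** If $K\ne0$, then $E$ contains no nonzero $\phi$-invariant rational subspace. Such a subspace would have an eigenvalue of modulus less than $t$.

### 4.1. The case $K=0$

Here congruence modulo $\Gamma$ is already a pattern. We remove its periods with a Toeplitz coloring.

For large $m$, the set $\Gamma\setminus\phi\Gamma$ consists of more than $|G|$ cosets of $\phi^m\Gamma$. Let $Y$ be the union of one $G$-orbit of these cosets. Let $\chi:E\to\{0,1\}$ be the indicator function of $\bigcup_{j\ge0}\phi^jY$. For each $k\geq 0$:

* $\chi$ takes both values on $\phi^k(\Gamma\setminus\phi\Gamma)$;
* $\chi$ is constant on $x+\phi^{k+m}\Gamma$ whenever $x\notin\phi^k\Gamma$.

Put $x\approx y$ if $y-x\in\phi^m\Gamma$ and $\chi(x)=\chi(y)$. Axiom (A1) is clear. Axiom (A3) follows from $\chi\circ g=\chi$ and $\chi(\phi x)=\max(1_Y(\phi x),\chi(x))$.

For (A2), choose $k$ so that each ball $B(x,r)$ contains at most one point of $\phi^k\Gamma$. If it contains none, then $x\approx_rx+v$ for all $v\in\phi^{k+m}\Gamma$. If it contains $\gamma_0$, choose
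$$\gamma_1\in(\gamma_0+\phi^{k+m}\Gamma)\setminus\phi^{k+m+1}\Gamma\quad\text{with}\quad\chi(\gamma_1)=\chi(\gamma_0).$$
One can take $\gamma_1=\gamma_0$ unless $\gamma_0\in\phi^{k+m}\Gamma$, and in that case both colors are available. Then $x\approx_rx+v$ for all $v\in\gamma_1-\gamma_0+\phi^{k+2m+1}\Gamma$. This proves (A2).

A nonzero period $v$ would lie outside some $\phi^k\Gamma$. But $\chi$ is constant on $v+\phi^{k+m}\Gamma$ and not on $\phi^{k+m}\Gamma$, a contradiction.

### 4.2. Constants

From now on $K\ne0$. Choose $1<b<a<t$ with $b$ greater than the spectral radius of $\phi$ on $K$. Choose $G$-invariant Euclidean norms with
$$|\phi x|\ge a|x|\quad(x\in E),\qquad|\phi y|\le b|y|\quad(y\in K).$$
Put $\theta=b/a<1$, and give $V$ the norm $\max(|z_E|,|z_K|)$. All balls in this section lie in $E$. Fix a smooth radial probability density $\xi$ on $E$, supported in $B^\circ(0,1)$.

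Make the following choices, in order.

1. Choose $\varepsilon\in(0,\frac12)$ with $\theta(1+3\varepsilon)\le1$.
2. Choose $R_0>2$ with $a(R_0-2)\ge R_0+1$. Put $R_1=R_0e^{1/\varepsilon}$. Choose $R_2>R_1$ with $a(R_2-R_1-2)\ge R_2+1$.
3. Replace $\Gamma$ by an integer multiple so that its nonzero vectors have norm greater than $R_1+R_2+2$.
4. Choose $L$ such that for every $(x,y)\in V$ there is $\gamma\in\Gamma$ with
$$|\gamma_E-x|<L,\qquad|\gamma_K-y|<\tfrac12. \tag{4.1}$$
This is possible by (F1) and the compactness of $V/\Gamma$.
5. Choose $\eta\in(0,\frac1{5b})$ so small that $\delta=5\eta\int|\nabla\xi|$ satisfies
$$\delta\le\varepsilon,\qquad\frac{\delta}{1-\theta}\le\frac1{4L}.$$
6. Choose a positive integer $q$ such that every point of $V$ is within $\eta$ of $\Gamma'=q^{-1}\Gamma$.

The rounding error $\delta$ is chosen after $L$. This is what will make Lemma 4.4 work.

### 4.3. The operator

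Let $\mathcal F$ be the set of $1$-Lipschitz maps $E\to K$. Vectors $\gamma\in\Gamma$ and elements $g\in\Delta$ act on maps $f:E\to K$ through their graphs:
$$(\tau_\gamma f)(x)=f(x+\gamma_E)-\gamma_K,\qquad g_*f=g\circ f\circ g^{-1}.$$

**Pinning.** A *pin* of $f\in\mathcal F$ is a point $\gamma\in\Gamma$ with $|f(\gamma_E)-\gamma_K|\le1$. Two pins satisfy $|\gamma_K-\gamma'_K|\le|\gamma_E-\gamma'_E|+2$. By choice 3, distinct pins therefore satisfy
$$|\gamma_E-\gamma'_E|>R_1+R_2. \tag{4.2}$$

Let $\beta:E\to[0,1]$ equal $1$ on $B_{R_0}$, equal $0$ outside $B_{R_1}$, and equal $1-\varepsilon\log(|x|/R_0)$ in between. Define
$$\mathsf Pf(x)=f(x)+\sum_{\gamma\text{ a pin of }f}\beta(x-\gamma_E)\,\big(\gamma_K-f(x)\big).$$
The summands have disjoint supports by (4.2). At distance $r\in(R_0,R_1)$ from $\gamma_E$, the derivative of $\mathsf Pf$ almost everywhere has norm at most
$$(1-\beta)+(1+r)\varepsilon/r\le1+2\varepsilon.$$
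Off these closed annuli, $\mathsf Pf$ is locally constant or equals $f$. Hence $\mathsf Pf$ is $(1+2\varepsilon)$-Lipschitz.

**Rounding.** For a $2$-Lipschitz map $h:E\to K$, put
$$\Sigma(h)=\{z\in\Gamma':|z_K-h(z_E)|\le3\eta\}.$$
Let $u_h(x)$ be the average of $z_K$ over all $z\in\Sigma(h)$ with $|z_E-x|\le\eta$. This set of $z$ is finite. It is nonempty because it contains any point of $\Gamma'$ within $\eta$ of $(x,h(x))$. The function $u_h$ is measurable, and $|u_h-h|\le5\eta$. Define
$$\mathsf Qh=\xi*u_h.$$
Differentiating $\mathsf Qh=\xi*h+\xi*(u_h-h)$ gives, for every convex open set $U$,
$$\operatorname{Lip}(\mathsf Qh|_U)\le\operatorname{Lip}\big(h|_{U+B^\circ(0,1)}\big)+\delta. \tag{4.3}$$
The restriction of $\mathsf Qh$ to $B(x,r)$ is determined by the finite set $\{z\in\Sigma(h):z_E\in B(x,r+2)\}$. In particular, it is determined by $h|_{B(x,r+2)}$.

Now define
$$\Phi f=\phi_*\,\mathsf Q\,\mathsf Pf.$$

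**Lemma 4.2.** *The operator $\Phi$ maps $\mathcal F$ to itself and preserves $G$-invariance. It satisfies $\Phi\tau_\gamma=\tau_{\phi\gamma}\Phi$ for $\gamma\in\Gamma$. If $f=f'$ on $B(x,r)$ with $r\ge R_2$, then $\Phi f=\Phi f'$ on $B(\phi x,r+1)$.*

*Proof.* We have $\operatorname{Lip}(\Phi f)\le\theta(1+2\varepsilon+\delta)\le1$. Both $\mathsf P$ and $\mathsf Q$ commute with $\tau_\gamma$ for $\gamma\in\Gamma$ and with $g_*$ for $g\in G$. Also $\phi_*\tau_\gamma=\tau_{\phi\gamma}\phi_*$, and $\phi$ normalizes $G$. This proves all but the last assertion.

The value $\mathsf Pf(y)$ depends only on $f|_{B(y,R_1)}$. So $\mathsf{QP}f=\mathsf{QP}f'$ on $B(x,r-R_1-2)$. The image of this ball under $\phi$ contains $B(\phi x,a(r-R_1-2))$, and $a(r-R_1-2)\ge r+1$. ∎

### 4.4. The fixed point

Let $\mathcal F_0$ consist of those $f\in\mathcal F$ that have $0$ as a pin.

**Lemma 4.3.** *We have $\Phi\mathcal F_0\subset\mathcal F_0$. There is a $G$-invariant $F\in\mathcal F_0$ with $\Phi F=F$ such that*
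$$\Phi^nf=F\ \text{ on }B_{R_0+n}\qquad\text{for all }f\in\mathcal F_0,\ n\ge1.$$

*Proof.* Let $f\in\mathcal F_0$. By (4.2),
$$\mathsf Pf=(1-\beta)f\quad\text{on }B_{R_2}. \tag{4.4}$$
In particular $\mathsf Pf=0$ on $B_{R_0}$. Hence $|\Phi f(0)|\le5b\eta\le1$, so $\Phi f\in\mathcal F_0$.

Let $f,f'\in\mathcal F_0$. Since $\mathsf Pf=\mathsf Pf'$ on $B_{R_0}$, we have $\Phi f=\Phi f'$ on $B_{a(R_0-2)}\supset B_{R_0+1}$.

Next suppose $f=f'$ on $B_r$, with $r\ge R_0$. Then $\Phi f=\Phi f'$ on $B_{r+1}$. For $r\ge R_2$ this is Lemma 4.2. For $r\le R_2$, equation (4.4) gives $\mathsf Pf=\mathsf Pf'$ on $B_r$, and $a(r-2)\ge r+1$.

By induction, $\Phi^nf=\Phi^nf'$ on $B_{R_0+n}$ for all $f,f'\in\mathcal F_0$. So the iterates of the zero function stabilize on every ball. Their limit $F$ is $G$-invariant, lies in $\mathcal F_0$, and has the displayed property. It is fixed by the last assertion of Lemma 4.2. ∎

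If $\gamma$ is a pin of $F$, then $\tau_\gamma F\in\mathcal F_0$ and $\tau_{\phi^n\gamma}F=\Phi^n\tau_\gamma F$. Therefore, for $n\ge1$,
$$\phi^n\gamma\text{ is a pin of }F,\qquad\text{and}\qquad\tau_{\phi^n\gamma}F=F\text{ on }B_{R_0+n}. \tag{4.5}$$

**Lemma 4.4.** *The set $Z=\{\gamma_E:\gamma\text{ is a pin of }F\}$ is relatively dense in $E$.*

*Proof.* Fix $n$ with $\theta^n\le1/(4L)$. Given $x\in E$, define convex open sets
$$U_0=B^\circ(x,L),\qquad U_{j+1}=\phi^{-1}U_j+B^\circ(0,1).$$
We claim that $Z$ meets $U_j+B_{R_1}$ for some $0\le j\le n$.

Suppose not. Then $\mathsf PF=F$ on each of these $U_j$. Since $F=\phi_*\mathsf{QP}F$, inequality (4.3) gives
$$\operatorname{Lip}(F|_{U_j})\le\theta\big(\operatorname{Lip}(F|_{U_{j+1}})+\delta\big)\qquad(0\le j<n).$$
Hence
$$\operatorname{Lip}(F|_{U_0})\le\theta^n+\frac\delta{1-\theta}\le\frac1{2L}.$$
Apply (4.1) to $(x,F(x))$. The resulting $\gamma$ has $\gamma_E\in U_0$ and $|F(\gamma_E)-\gamma_K|\le\frac12+\frac12$. So $\gamma$ is a pin, a contradiction.

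By (4.5) we have $\phi Z\subset Z$. Thus $Z$ meets $\bigcup_{j\le n}\phi^j(U_j+B_{R_1})$. This union is the translate by $x$ of a bounded set independent of $x$. ∎

### 4.5. The pattern

Define $x\approx y$ if there is $\gamma\in\Gamma$ with
$$\gamma_E=y-x\qquad\text{and}\qquad\tau_\gamma F=F\text{ on }B(x,R_2).$$
This is an equivalence relation. If $\tau_\gamma F=F$ on $B(x,R_2+r)$, then $x\approx_rx+\gamma_E$.

*Axiom (A1).* In the definition, $\gamma_K=F(y)-F(x)$. So $|\gamma|=|y-x|$, and $\Gamma$ is discrete.

*Axiom (A3).* Apply the last assertion of Lemma 4.2 to $F$ and $\tau_\gamma F$. It gives $\tau_{\phi\gamma}F=F$ on $B(\phi x,R_2)$, so $\phi x\approx\phi y$. Invariance under $G$ follows from the $G$-invariance of $F$.

*Axiom (A2).* Fix $r$. We first show that one bounded set meets every $\approx_r$-class.

Let $c$ be the covering radius of $\Gamma$, and put $r_1=c+R_2+r$. For $x\in E$, choose $\gamma^x\in\Gamma$ within $c$ of $(\phi^{-1}x,\mathsf PF(\phi^{-1}x))$. The map $h_x=\tau_{\gamma^x}\mathsf PF$ is $2$-Lipschitz, with $|h_x(0)|\le3c$. So the part of $\Sigma(h_x)$ over $B_{r_1+2}$ lies in a finite subset of $\Gamma'$ independent of $x$. Consequently the functions
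$$\tau_{\phi\gamma^x}F=\phi_*\mathsf Qh_x$$
have only finitely many distinct restrictions to $\phi B_{r_1}$. Let $x_1,\dots,x_k$ realize them all.

Suppose $x$ and $x_i$ give the same restriction, and put $u=x-\phi\gamma^x_E$. Then $u\in\phi B_c$, so $B(u,R_2+r)\subset\phi B_{r_1}$. It follows that $x\approx_ru+\phi\gamma^{x_i}_E$. These last points range over a bounded set, say within $B_{r_2}$.

Now choose $n\ge1$ with $R_0+n\ge r_2+R_2+r$. By (4.5), the $\approx_r$-class of each $y\in B_{r_2}$ contains $y+\phi^nZ$. Lemma 4.4 gives (A2).

*No periods.* If $v$ is a period, then $F(\cdot+v)-F$ is locally constant, hence constant. So $v=\gamma_E$ for some $\gamma$ in the group
$$\Pi=\{\gamma\in\Gamma:\tau_\gamma F=F\}.$$
By Lemma 4.2, $\phi\Pi\subset\Pi$. Every $z\in\Pi$ satisfies $|z_K|\le|z_E|$. By homogeneity and continuity, so does every $z$ in the real span of $\Pi$. This span is $\phi$-invariant, so it is the sum of its intersections with $E$ and $K$. The inequality then puts it inside $E$. By (F2) it is zero.

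This proves Proposition 4.1. ∎

## 5. Necessity

We prove that (1) implies (2) in Theorem B. The lift is Thurston's, the ergodic averaging is Kwapisz's [Kw], and the use of almost tangential return vectors comes from [KS].

We use one result from tiling theory: *the translation action on the orbit closure of a self-affine tiling is uniquely ergodic* [LMS, S1]. Consequently, if a continuous function of $x$ is determined by the tiling within a fixed distance of $x$, as seen from $x$, then its averages over $B(x,r)$ converge as $r\to\infty$, uniformly in $x$, to a constant.

### Step 1: the lift and its linear part

Let $J$ be the group generated by all $v$ such that $T+v\sim T$ for some tile $T$. Then $\phi J\subset J$ and $GJ=J$. Choose one tile $T_i$ of each type, and put $\alpha(T_i+v)=v$ when $T_i+v\sim T_i$. Thus
$$\alpha(T+v)=\alpha(T)+v\quad\text{whenever }T+v\sim T. \tag{5.1}$$
By FLC, the differences $\alpha(T)-\alpha(T')$ for intersecting tiles form a finite set. Any two tiles are joined by a chain of intersecting tiles, so these differences generate $J$. Hence $W=\mathbb QJ$ is an integral representation of $\Delta$.

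Put $V=W\otimes\mathbb R$, and write $\hat v=v\otimes1$ for $v\in W$. The linear map $\pi:V\to X$ with $\pi\hat v=v$ is $\Delta$-equivariant.

Choose a smooth compactly supported function $b_{T_i}\ge0$, positive on $T_i$. Translate it to obtain $b_T$ for each tile $T$ of that type. Define $\iota:X\to V$ by
$$\iota(x)=\frac{\sum_Tb_T(x)\,\widehat{\alpha(T)}}{\sum_Tb_T(x)}.$$
By FLC, $\iota=\widehat{\alpha(T)}+O(1)$ on $T$, uniformly in $T$. With (5.1), self-affinity and symmetry, this shows that
$$\pi\iota(x)-x,\qquad\iota(\phi x)-\phi\iota(x),\qquad\iota(gx)-g\iota(x)\quad(g\in G) \tag{5.2}$$
are bounded functions of $x$.

The derivative of $\iota$ depends only on differences of $\alpha$ on nearby tiles. So it is bounded and locally determined, and its ball averages converge uniformly to a linear map $s:X\to V$. Given $\epsilon>0$, averaging $\iota$ over balls of a large fixed radius changes it by a bounded amount and brings its derivative within $\epsilon$ of $s$. Therefore
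$$|\iota(x)-\iota(y)-s(x-y)|\le\omega(|x-y|) \tag{5.3}$$
for a nondecreasing function $\omega$ with $\omega(r)=o(r)$ as $r\to\infty$.

By (5.2) and (5.3), $\pi s=\mathrm{id}$ and $s$ is $\Delta$-equivariant. So $V=E\oplus K$, where $E=s(X)\cong X$ and $K=\ker\pi$ are $\Delta$-invariant. The next two steps prove the following.

**Claim.** *For every $t>1$, the rational hull of $E^{\le t}$ lies in $E\oplus K^{<t}$.*

### Step 2: fast coordinates are constant in slow directions

Let $\kappa:V\to K^{\ge t}$ be the projection along $E\oplus K^{<t}$. Since $\phi$ is expanding on $K^{\ge t}$, (5.2) shows that
$$f(x)=\lim_{n\to\infty}\phi^{-n}\kappa\,\iota(\phi^nx)$$
exists and differs from $\kappa\iota(x)$ by a bounded amount. We have $\kappa s=0$, so after enlarging $\omega$,
$$f(\phi x)=\phi f(x),\qquad|f(x)-f(y)|\le\omega(|x-y|).$$
If $x\in T$ and $T+v\sim T$, then $\iota(\phi^nx+\phi^nv)=\iota(\phi^nx)+\phi^n\hat v+O(1)$. Hence
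$$f(x+v)=f(x)+\kappa\hat v. \tag{5.4}$$

We show that $f$ is invariant under translation by $Y=X^{\le t}$. Choose $\phi$-invariant flags
$$0=Y_0\subset Y_1\subset\dots\subset Y,\qquad0=K_0\subset K_1\subset\dots\subset K^{\ge t}$$
with irreducible successive quotients. In suitable norms, $\phi$ is a similarity on each quotient. Its ratio is at most $t$ on $Y_i/Y_{i-1}$ and at least $t$ on $K_j/K_{j-1}$.

Assume $f$ is $Y_{i-1}$-invariant. Let $j$ be least such that $f(x+u)-f(x)\in K_j$ for all $x\in X$ and $u\in Y_i$. Suppose $j>0$. Modulo $Y_{i-1}$, the vector $\phi^nu$ has length $O(t^n)$. Thus
$$\phi^n\big(f(x+u)-f(x)\big)=f(\phi^nx+\phi^nu)-f(\phi^nx)=o(t^n).$$
This forces $f(x+u)-f(x)$ to vanish in $K_j/K_{j-1}$, contradicting minimality. So $j=0$, and $f$ is $Y_i$-invariant. By induction, $f$ is $Y$-invariant.

With the seminorm $\|x\|=\operatorname{dist}(x,Y)$, we now have $|f(x)-f(y)|\le\omega(\|x-y\|)$.

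### Step 3: proof of the Claim

Let $D=\dim V$ and $r\ge2D+2$. Let $\Lambda_r$ be the set of $v$ such that $T+v\sim T$ for every tile $T$ meeting $B_r$. It is relatively dense by repetitivity. By $Y$-invariance, (5.4) holds for $v\in\Lambda_r$ whenever $\|x\|\le r$. Put
$$A_r=\{v-v':v,v'\in\Lambda_r,\ \|v-v'\|\le1\}.$$
Applying (5.4) twice gives
$$f(x+w)=f(x)+\kappa\hat w\qquad(w\in A_r,\ \|x\|\le r-1). \tag{5.5}$$

The real span of $\{\hat w:w\in A_r\}$ contains $s(Y)=E^{\le t}$. Indeed, given $y\in Y$, choose $v_j\in\Lambda_r$ with $v_j=jy+O(1)$. These vectors are bounded modulo $Y$, so along a subsequence all their differences lie in $A_r$. By (5.1) and (5.3),
$$\hat v_j=\iota(v_j)+O(1)=j\,s(y)+o(j).$$
Hence $(\hat v_j-\hat v_{j_0})/j\to s(y)$ along the subsequence, where $j_0$ is its first index. The span is rational, so it contains the rational hull $H$ of $E^{\le t}$.

Fix $z\in H$ with $\|\pi z\|\le1$. Write $z=\sum c_i\hat w_i$, with at most $D$ terms and $w_i\in A_r$. Follow the point $\sum\lfloor uc_i\rfloor w_i$ as $u$ increases from $0$ to $r/2$, performing simultaneous jumps one at a time. This gives a finite path with steps $\pm w_i$ from $0$ to $w=\sum\lfloor rc_i/2\rfloor w_i$.

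Each vertex differs from some $u\,\pi z$ by $\sum e_iw_i$ with $|e_i|\le1$. So each vertex has seminorm at most $r/2+D\le r-1$. Summing (5.5) along the path gives $\kappa\hat w=f(w)-f(0)$, and hence $|\kappa\hat w|\le\omega(r)$. Also $|\kappa\hat w_i|=|f(w_i)-f(0)|\le\omega(1)$. Therefore
$$\tfrac r2\,|\kappa z|\le\omega(r)+D\,\omega(1).$$
Letting $r\to\infty$ gives $\kappa z=0$. By homogeneity $\kappa H=0$, which is the Claim.

### Step 4: decomposition

The primary decomposition of $W$ induces decompositions of $E$ and $K$, and the Claim passes to each component. So assume that $W$ is primary, with irreducible polynomial $p$, and that $E\ne0$.

Let $t_1<\dots<t_k$ be the moduli of the eigenvalues of $\phi$ on $E$. Let $H_i$ be the rational hull of $E^{\le t_i}$, and put $H_0=0$. These subspaces are increasing and $\Delta$-invariant. By the Claim,
$$H_i^{\ge t_i}\subset E,\qquad H_i^{=t_i}=E^{=t_i}. \tag{5.6}$$

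We show that $H_i$ has a rational $\Delta$-invariant complement in $V$. Choose a root $\mu$ of $p$ with modulus $t_i^\nu$. By (5.6), the generalized $\mu$-eigenspaces of $\phi^\nu$ in $H_i\otimes\mathbb C$ and in $E\otimes\mathbb C$ coincide. This common space has a $\phi^\nu$-invariant complement in the full generalized $\mu$-eigenspace, supplied by $K\otimes\mathbb C$.

Field automorphisms of $\mathbb C$ act on $W\otimes\mathbb C$. They preserve $H_i\otimes\mathbb C$, commute with $\phi^\nu$, and permute the roots of $p$ transitively. So such a complement exists at every root, and there is a complex projection onto $H_i\otimes\mathbb C$ commuting with $\phi^\nu$.

Being a projection onto this subspace that commutes with $\phi^\nu$ is a system of linear equations over $\mathbb Q$. Hence there is a rational solution. Averaging its conjugates over the finite group $\Delta/\langle\phi^\nu\rangle$ makes it $\Delta$-equivariant, and its kernel is the required complement.

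We can therefore write $H_i=H_{i-1}\oplus V_i$, with $V_i$ rational and $\Delta$-invariant. By (5.6), $V_i^{\ge t_i}\subset E$ and
$$E^{=t_j}=H_j^{=t_j}=\bigoplus_{i\le j}V_i^{=t_j}.$$
Thus $E=\bigoplus_iV_i^{\ge t_i}$ is a direct sum of dominant representations. ∎

## 6. Proofs of the main results

**Theorems A and B.** In Theorem B, §5 proves (1)⇒(2), and (3)⇒(1) is trivial. Assume (2). Proposition 4.1 and the product construction give a pattern on $X$ with no nonzero period. Proposition 3.1 turns it into a $G$-symmetric self-affine tiling with expansion $\phi$ and with $0$ interior to a tile. By (3.1), a period of the tiling is a period of the pattern. This proves (3).

Theorem A is the case $G=\{1\}$, by Lemma 2.1. ∎

**Corollary C.** Suppose $\lambda$ is complex Perron and $G\subset GL_k(\mathbb Q(\lambda))$. Then $W=\mathbb Q(\lambda)^k$ is integral and $(W\otimes\mathbb R)^{\ge|\lambda|}\cong\mathbb F^k$. So Theorem B gives a tiling.

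Conversely, suppose a tiling exists. By Theorem A, $\lambda$ is complex Perron. Write $X=\mathbb F^k\cong\bigoplus(W_i\otimes\mathbb R)^{\ge t_i}$ with nonzero summands, so that $t_i\le|\lambda|$. Let $p$ be the minimal polynomial of $\lambda$, and let $W'$ be the kernel of $p(\phi)$ in $\bigoplus W_i$. Then $W'$ is a representation of $G$ over $\mathbb Q(\lambda)$, with $\lambda$ acting as $\phi$.

The representation $W'\otimes_{\mathbb Q(\lambda)}\mathbb F$ is isomorphic to the $\lambda$-eigenspace of $\phi$ in $\bigoplus W_i\otimes\mathbb F$. This is the $\lambda$-eigenspace in $X\otimes_{\mathbb R}\mathbb F$, which is isomorphic to $\mathbb F^k$ as a representation of $G$ over $\mathbb F$. So $G$ is conjugate into $GL_k(\mathbb Q(\lambda))$. ∎

**Theorem D.** Say that a tiling *agrees at $x$ and $y$ to radius $r$* if translation by $y-x$ carries the tiles meeting $B(x,r)$ onto those meeting $B(y,r)$, preserving types. A tiling $\mathcal T'$ is *locally derivable* from $\mathcal T$ if, for some $R$, agreement of $\mathcal T$ at two points to radius $R$ implies agreement of $\mathcal T'$ there to radius $0$. A repetitive FLC tiling $\mathcal T$ is *pseudo-self-affine with expansion $\phi$* if it is locally derivable from $\phi\mathcal T$.

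Let $\mathcal T$ be such a tiling, with derivation radius $R$. Use a norm with $|\phi x|\ge a|x|$ and $a>1$, and choose $r>0$ with $ar\ge r+R$. Put $x\approx y$ if $\mathcal T$ agrees at $x$ and $y$ to radius $r$.

Axiom (A1) holds because there are finitely many tile shapes, each with nonempty interior. Axiom (A2) follows from FLC and repetitivity. If $x\approx y$, then $\phi\mathcal T$ agrees at $\phi x$ and $\phi y$ to radius $ar$. So $\mathcal T$ agrees there to radius $ar-R\ge r$, which is (A3) with $G$ trivial.

Proposition 3.1 now gives a self-affine tiling with expansion $\phi$. The two implications in (3.1) say that each of the two tilings is locally derivable from the other. ∎

## References

[Ke] R. Kenyon, *The construction of self-similar tilings*, Geom. Funct. Anal. 6 (1996), 471–488.

[KS] R. Kenyon and B. Solomyak, *On the characterization of expansion maps for self-affine tilings*, Discrete Comput. Geom. 43 (2010), 577–593.

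[Kw] J. Kwapisz, *Inflations of self-affine tilings are integral algebraic Perron*, Invent. Math. 205 (2016), 173–220.

[Li] D. Lind, *The entropies of topological Markov shifts and a related class of algebraic integers*, Ergodic Theory Dynam. Systems 4 (1984), 283–300.

[LMS] J.-Y. Lee, R. V. Moody and B. Solomyak, *Consequences of pure point diffraction spectra for multiset substitution systems*, Discrete Comput. Geom. 29 (2003), 525–560.

[PS] N. Priebe and B. Solomyak, *Characterization of planar pseudo-self-similar tilings*, Discrete Comput. Geom. 26 (2001), 289–306.

[S1] B. Solomyak, *Dynamics of self-similar tilings*, Ergodic Theory Dynam. Systems 17 (1997), 695–738; corrections, 19 (1999), 1685.

[S2] B. Solomyak, *Pseudo-self-affine tilings in $\mathbb R^d$*, arXiv:math/0510014.

[S3] B. Solomyak, *Delone sets and dynamical systems*, arXiv:1802.02370.

[Th] W. Thurston, *Groups, tilings and finite state automata*, AMS Colloquium lecture notes, 1989.
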